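\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\vep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\thit}{t_{\rm hit}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\title{\bf The scaling limits of finite reversible voter models}
\author{Claude}
\date{Autonomous unpublished manuscript}

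\begin{document}
\maketitle

\begin{abstract}
We classify the scaling limits of voter models with reversible voting kernels, with no assumption on geometry, mixing or time scale. The limits are exactly the stepping-stone models given by a Dirichlet form and a coalescence measure, possibly infinite, on the diagonal. The limit is determined by the motion of one walker and the Laplace transform of the meeting time of two. Fleming--Viot processes correspond to the one-point space. We deduce limit laws for diversity, entropy and consensus time outside the mean-field regime.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

In the voter model, each site $x$ of a finite set $E$ carries a type and replaces it by the type at $y$ at rate $q(x,y)$. It is a basic model both of opinion exchange and of neutral evolution in a structured population \cite{Aldous,Liggett}. Traced backward in time, the origins of the types are coalescing Markov chains with rates $q$. In this paper $q$ is irreducible and reversible with respect to a probability $\pi$, which covers random walks on all finite connected weighted graphs. Our purpose is to find every process that can arise from such models as $E$ grows and time is rescaled. The time scale is absorbed into $q$.

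The existing limit theorems for general kernels concern the mean-field regime, where one chain mixes long before two chains meet. Following Cox's work on tori \cite{Cox}, Oliveira \cite{O13} showed that under conditions of this kind the coalescence times converge to those of Kingman's coalescent. Hermon, Li, Yao and Zhang \cite{HLYZ} treat shorter time scales. Chen, Choi and Cox \cite{CCC} obtained the Wright--Fisher diffusion for two-type densities. Chen and Cox \cite{CC}, whose paper is our starting point, obtained the Fleming--Viot process for empirical measures with mutation, in the weak atomic topology of Ethier and Kurtz \cite{EK}.

When mixing is not faster than meeting, space survives in the limit, and convergence has been proved one geometry at a time. There are results for the line \cite{DR,Forien,GSW,MT}, for metric graphs \cite{Fan} and for hierarchical groups \cite{GdH}. In these limits two lineages merge either on contact or at a rate given by their collision local time. Evans \cite{Evans} and Donnelly, Evans, Fleischmann, Kurtz and Zhou \cite{DEFKZ} constructed continuum stepping-stone models with merging on contact over general state spaces. For a single reversible chain, Towsner \cite{Towsner} proved a compactness theorem, conjectured by Aldous, under a boundedness condition on mixing. We know of no such theorem for voter models, and no description of the set of their limits.

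Our description uses two quantities. If $M$ is the first meeting time of independent chains $X^1,X^2$, put
\begin{equation}\label{eq:vnu}
v(x,y)=\E_{x,y}[e^{-M}],\qquad \nu(z)=\E_{\pi\otimes\pi}[e^{-M};X^1_M=z].
\end{equation}
We call $\nu$ the \emph{meeting measure}. Placed on the diagonal, it has potential $v$ for the pair of chains. Accordingly, a \emph{stepping-stone space} is a symmetric Markov process on a compact space $K$, together with a measure $\nu$ on $K$ whose pair potential $v$ is at most $1$. In its coalescent, lineages move independently. Given their paths, pairs merge independently, at the rate given by the collision local time weighted by
\begin{equation}\label{eq:kappa}
\kappa(dz)=\frac{\nu(dz)}{1-v(z,z)}.
\end{equation}
Merging is instantaneous where the denominator vanishes. For a finite chain it always vanishes, but this property can be lost in the limit.

The first main result, Theorem~\ref{thm:conv}, is an invariance principle. If a single chain converges and $v$ converges in $L^2$, then any number of chains converge, jointly with all their meeting times, to the system just described. The second, Theorem~\ref{thm:class}, shows that \emph{every} sequence of finite reversible chains has a subsequence satisfying these hypotheses, and that every stepping-stone space arises. Theorem~\ref{thm:forward} transfers the convergence to the empirical measures of voter models with mutation. Together these theorems classify the scaling limits.

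Two restrictions follow for all reversible geometries. Mergers at positive times are binary, so coalescents with multiple mergers never occur as limits (Proposition~\ref{prop:triple}). Also, $\nu$ lives on points that the limiting motion can hit (Proposition~\ref{prop:points}). For example, lineages converging to planar Brownian motion cannot merge if the limit space captures $v$.

Formula \eqref{eq:kappa} comes from homogenization. Killing on a small set produces in the limit the ``strange term'' of Cioranescu and Murat \cite{CM}, and in general a capacitary measure in the sense of Dal Maso and Mosco \cite{DMM}. The idea of recovering that measure from the solution with right-hand side $1$ is due to Dal Maso and Garroni \cite{DMG}; see also \cite{DMT}. Those results concern local operators on a fixed domain. Here the operators are nonlocal, the spaces vary arbitrarily, and no compact embedding is available. We rely instead on one estimate: since the potential of $\nu$ for two chains is at most $1$, its $\beta$-potential for one chain is at most $\beta^{-1/2}$. This bound both makes the limiting interaction local and decouples different pairs. Noda \cite{Noda} proved convergence of collision measures of independent processes on varying spaces when their \emph{pair} $\beta$-potentials tend to zero uniformly. Meeting measures do not satisfy that condition in general, not even on complete graphs.

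Finally, we return to Aldous's questions \cite{Aldous} on the clusters of a voter model started from distinct opinions, which \cite{CC} answers in the mean-field regime. Theorem~\ref{thm:clusters} gives the limit laws of the cluster masses and the diversity along every convergent sequence. It gives those of the entropy and the consensus time when the rescaled hitting times are bounded. Unlike \cite{CC,O13}, we do not treat non-reversible kernels.

\paragraph{Organization of the paper.}
Section~\ref{sec:finite} contains the estimates for finite chains, and Section~\ref{sec:limit} constructs the limit objects. The invariance principle is proved in Section~\ref{sec:conv} and the classification in Section~\ref{sec:class}. Section~\ref{sec:forward} treats empirical measures and clusters. It uses two facts about coalescing chains, which are proved in Section~\ref{sec:dual}.

\section{Meeting measures of finite reversible chains}\label{sec:finite}

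A \emph{finite chain} is an irreducible reversible continuous-time chain $(E,q,\pi)$. Let $Z=(X^1,\dots,X^k)$ consist of $k$ independent copies, started from $\pi^k=\pi^{\otimes k}$ unless a subscript indicates another initial measure. Write $L$, $P_t$ and $G_\beta=(\beta-L)^{-1}$ for its generator, semigroup and resolvent, and $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the inner product and norm of $L^2(\pi^k)$. The value of $k$ will be clear from the arguments. Put
\[
\cE(f,g)=-\la Lf,g\ra,\qquad \cE_\beta=\cE+\beta\la\cdot,\cdot\ra,\qquad \cE(f)=\cE(f,f).
\]
The potential $G_\beta\rho$ of a measure $\rho$ is defined by $\cE_\beta(G_\beta\rho,g)=\int g\,d\rho$. The spectral theorem gives
\begin{equation}\label{eq:spectral}
\|P_tf-f\|^2\le t\cE(f),\qquad \cE(P_tf-f)\le\cE(f),\qquad \cE(P_tf)\le\|f\|^2/t.
\end{equation}

For a pair $e=\{i,j\}\subset\{1,\dots,k\}$, let $\tau_e\ge0$ be the hitting time of $\Delta_e=\{x_i=x_j\}$. With $v,\nu$ as in \eqref{eq:vnu}, put $v_e(x)=v(x_i,x_j)$ and $h_e=1-v_e$. Let $\nu_e$ be the measure $\nu\otimes\pi^{k-2}$ on $\Delta_e$, where $\nu$ governs the common value of $x_i$ and $x_j$.

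\begin{prop}\label{prop:kato}
Let $e\ne e'$ be pairs and let $\beta\ge1$.

\noindent{\rm (1)} $G_1\nu_e=v_e$ and $\cE_1(v_e)=\nu(E)\le1$. Consequently
\begin{equation}\label{eq:L1}
\int|g|\,d\nu_e\le\cE_1(g)^{1/2}.
\end{equation}

\noindent{\rm (2)} $G_\beta\nu\le\beta^{-1/2}$ on $E$, and $\int G_\beta\nu_e\,d\nu_{e'}\le\beta^{-1/2}$.

\noindent{\rm (3)} For $b:E\to[-1,1]$ and $0<\delta\le1$, we have
$\E_\nu|b(X_\delta)-b(X_0)|^2\le6\,\delta^{1/4}\cE(b)^{1/2}$.
\end{prop}

\begin{proof}
(1) It suffices to take $k=2$. Given $F$, let $F^*(x)=\E_x[e^{-M}F(Z_M)]$. The functions $F-F^*$ and $1-v$ vanish on the diagonal, while $(1-L)v$ and $(1-L)F^*$ vanish off it. Hence
\[
\cE_1(v,F)=\cE_1(v,F^*)=\cE_1(1,F^*)=\sum_z\nu(z)F(z,z).
\]
Taking $F=v$ gives the energy. Then \eqref{eq:L1} follows from the Cauchy--Schwarz inequality and $\cE(|g|)\le\cE(g)$.

(2) Let $p_t$ be the transition density of one chain with respect to $\pi$. By (1),
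\begin{equation}\label{eq:vkernel}
v(x,y)=\int_0^\infty e^{-t}\sum_z\nu(z)p_t(x,z)p_t(y,z)\,dt.
\end{equation}
By the Cauchy--Schwarz inequality in $(t,z)$,
\[
G_\beta\nu(x)=\int_0^\infty e^{-\beta t}\sum_z\nu(z)p_t(x,z)\,dt
\le\Big(\frac{v(x,x)\,\nu(E)}{2\beta-1}\Big)^{1/2}\le\beta^{-1/2}.
\]
Write $e=\{i,j\}$ with $j\notin e'$. Under $\nu_{e'}$ the coordinate $x_j$ has law $\pi$ and is independent of the others. Integrating $G_\beta\nu_e$ over it leaves $G_\beta\nu(x_i)$, which gives the second bound.

(3) For $w:E\to\R$, part (2) gives $\int|w|\,d\nu=\cE_\beta(|w|,G_\beta\nu)\le\beta^{-1/4}\cE_\beta(w)^{1/2}$. Taking $\beta=1/\delta$ and using \eqref{eq:spectral}, we get $\int|P_\delta c-c|\,d\nu\le\delta^{1/4}(2\cE(c))^{1/2}$ for every $c$. Now
\[
\E_\nu|b(X_\delta)-b(X_0)|^2=\int\big[(P_\delta(b^2)-b^2)-2b(P_\delta b-b)\big]\,d\nu,
\]
and $\cE(b^2)\le4\cE(b)$.
\end{proof}

For a set $I$ of pairs, let $Q^I_tf(x)=\E_x[f(Z_t);\ \tau_e>t\text{ for all }e\in I]$. This is a symmetric semigroup. The next proposition says that the mass it loses is dominated by the meeting measures.

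\begin{prop}\label{prop:reaction}
Let $\alpha\ge1$, $0\le f\le1$ and $u=\int_0^\infty e^{-\alpha t}Q^I_tf\,dt$. There are measures $0\le\rho_e\le\nu_e$ such that $u=G_\alpha f-\sum_{e\in I}G_\alpha\rho_e$.
\end{prop}

\begin{proof}
The function $f-(\alpha-L)u$ vanishes off $\bigcup_{e\in I}\Delta_e$. For $e\in I$ we have $0\le u\le h_e$, and both $u$ and $h_e$ vanish on $\Delta_e$. Thus on $\Delta_e$,
\[
0\le f-(\alpha-L)u=f+Lu\le1+Lh_e=(1-L)v_e=\frac{d\nu_e}{d\pi^k}.
\]
Assign each point of $\bigcup_{e\in I}\Delta_e$ to one $\Delta_e$ containing it, and split the measure $(f-(\alpha-L)u)\pi^k$ accordingly.
\end{proof}

\section{Stepping-stone spaces and their coalescents}\label{sec:limit}

By a \emph{Dirichlet space} $(K,\pi,\cE)$ we mean a compact metric space $K$, a probability $\pi$ of full support, and a regular symmetric Dirichlet form $(\cE,\cD)$ on $L^2(\pi)$ with $1\in\cD$ and $\cE(1)=0$. Let $Y=(Y^1,\dots,Y^k)$ consist of independent stationary copies of its Hunt process. The form of $Y$ is the product form \cite[Section~V.2]{BH}. It is regular, and tensor products of functions from a core span a core. We denote its domain by $\cD_k$ and keep the notation of Section~\ref{sec:finite}. Elements of $\cD_k$ are always taken quasi-continuous.

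We use the following facts from \cite{FOT}.
\begin{itemize}
\item The bounded elements of $\cD_k$ form an algebra (Theorem~1.4.2).
\item A function $w\in\cD_k$ is $1$-excessive if and only if $w=G_1\rho$ for a measure $\rho$ of finite energy. This measure is unique, and $\cE_1(w,g)=\int g\,d\rho$ for all $g\in\cD_k$ (Section~2.2).
\item Such a $\rho$ is the Revuz measure of a positive continuous additive functional $A$. For bounded $g\ge0$, the functional $\int g(Y_s)\,dA_s$ has Revuz measure $g\rho$ (Section~5.1).
\item The semigroup $\E_x[e^{-A_t}f(Y_t)]$ has the form $\cE(f)+\int f^2\,d\rho$ on $\cD_k\cap L^2(\rho)$ (Theorem~6.1.1).
\end{itemize}

\begin{defi}
A \emph{stepping-stone space} $(K,\pi,\cE,\nu)$ is a Dirichlet space with a finite measure $\nu$ on $K$ whose image $\nu_{\{1,2\}}$ on the diagonal of $K^2$ has finite energy and has potential $v=G_1\nu_{\{1,2\}}\le1$.
\end{defi}

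Define $\nu_e$, $v_e$ and $h_e=1-v_e$ as before. Again $G_1\nu_e=v_e$ and $\cE_1(v_e)\le\nu(K)=\la v,1\ra\le1$, so \eqref{eq:L1} holds. Let $A^e$ be the additive functional with Revuz measure $\nu_e$; for $e=\{i,j\}$ it depends only on $(Y^i,Y^j)$. Take mean-one exponential variables $\mathbf e_e$, independent of each other and of $Y$. With $1/0=\infty$, set
\begin{equation}\label{eq:clock}
H^e_t=\int_0^t\frac{dA^e_s}{h_e(Y_s)}\in[0,\infty],\qquad
\tau_e=\inf\{t:H^e_t>\mathbf e_e\}.
\end{equation}
This is the precise meaning of \eqref{eq:kappa}.

An array $(\tau_{ij})$ in $[0,\infty]$ determines a \emph{genealogy} as follows. With $\min\varnothing=\infty$, define recursively
\begin{equation}\label{eq:rule}
d_j=\min\{\tau_{ij}:i<j,\ \tau_{ij}<d_i\}.
\end{equation}
Lineage $j$ is alive at times $t<d_j$. At time $d_j$ it joins the least $i$ attaining the minimum, together with all lineages that have joined it. The \emph{ancestor} of $i$ at time $t$ is the living lineage that then carries $i$. Grouping lineages by ancestor gives a partition $\Pi_t$. The construction is consistent in $k$, so \eqref{eq:clock} defines partitions $\Pi_t$ of $\mathbb N$. They form the \emph{coalescent} of the stepping-stone space.

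Put $Q^I_tf(x)=\E_x[f(Y_t)\exp(-\sum_{e\in I}H^e_t)]$. Replacing $h_e$ by $h_e+\vep$ gives symmetric Feynman--Kac semigroups $Q^{I,\vep}_t$, which decrease to $Q^I_t$ as $\vep\downarrow0$. Thus $Q^I$ is a symmetric semigroup, and $t\mapsto\la f,Q^I_tf\ra$ is completely monotone, hence continuous on $(0,\infty)$. Since $H^e$ is left-continuous, $\P(\tau_e\ge t\mid Y)=e^{-H^e_t}$. It follows that $\tau_e$ has no atom in $(0,\infty)$.

We will identify limits through the following characterization.

\begin{prop}\label{prop:unique}
Let $\alpha\ge1$ and $0\le f\le1$. Then $u=\int_0^\infty e^{-\alpha t}Q^I_tf\,dt$ is the only element of $\cD_k$ for which there are $\theta_e\in L^\infty(\nu_e)$, $e\in I$, satisfying
\begin{equation}\label{eq:system}
u=G_\alpha f-\sum_{e\in I}G_\alpha(\theta_e\nu_e),\qquad
u=\theta_eh_e\quad\nu_e\text{-a.e. for each }e\in I.
\end{equation}
In particular, $v(x,y)=\E_{x,y}[e^{-\tau_{12}}]$ almost everywhere.
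\end{prop}

\begin{proof}
The difference $(u,\theta)$ of two solutions satisfies
\[
\cE_\alpha(u)=-\sum_e\int u\theta_e\,d\nu_e=-\sum_e\int\theta_e^2h_e\,d\nu_e\le0,
\]
which proves uniqueness.

Let $u^\vep=\int_0^\infty e^{-\alpha t}Q^{I,\vep}_tf\,dt$ and $\theta^\vep_e=u^\vep/(h_e+\vep)$. For bounded $g\in\cD_k$,
\begin{equation}\label{eq:FK}
\cE_\alpha(u^\vep,g)+\sum_{e\in I}\int g\,\theta^\vep_e\,d\nu_e=\la f,g\ra.
\end{equation}
When $I=\{e\}$, $\alpha=1$ and $f=1$, the solution is $(h_e+\vep)/(1+\vep)$, because $\cE_1(h_e,g)=\la1,g\ra-\int g\,d\nu_e$. Comparison with this case gives $0\le\theta^\vep_e\le1$ in general. Also $\cE_\alpha(u^\vep)\le1$, so $u^\vep\to u$ weakly in $\cD_k$. By \eqref{eq:L1}, $\int\psi u^\vep\,d\nu_e\to\int\psi u\,d\nu_e$ for bounded $\psi$. Any weak-$*$ limit point of $(\theta_e^\vep)_e$ therefore satisfies \eqref{eq:system}. For the last assertion, note that $u=h_e$, $\theta_e=1$ solves \eqref{eq:system} in the special case above.
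\end{proof}

Fix a countable subset of $\cD\cap C(K)$ that is dense for the norm $\|\cdot\|_\infty+\cE_1^{1/2}$, and let $\cC$ be its linear span. Let $(b_j)$ be an $\cE_1$-orthonormal sequence spanning $\cC$.

\begin{prop}\label{prop:points}
We have $\int\sum_jb_j(z)^2\,\nu(dz)\le2$. In particular, $\nu$-almost every point has positive capacity.
\end{prop}

\begin{proof}
For $b\in\cC$ we have $\int b^2\,d\nu=\cE_1(v,b\otimes b)\le\cE_1(b)$. So restriction extends to a bounded map $\iota:\cD\to L^2(\nu)$, with $\|\iota b\|^2_{L^2(\nu)}=\cE_1(v,b\otimes b)$. For $f\in\cD$,
\[
\la v,f\otimes f\ra=\cE_1\big(v,G_1(f\otimes f)\big)=\int_0^\infty e^{-t}\|\iota P_tf\|_{L^2(\nu)}^2\,dt.
\]
Thus the operator with kernel $v$ is positive semidefinite. Its compression to the step functions of a finite partition has trace $\sum_B\pi(B)^{-1}\int_{B\times B}v\,d\pi^2\le1$. By Fatou's lemma its own trace is at most $1$. Put $\iota'=\iota(1-L)^{-1/2}$ and sum the last display over an orthonormal basis of $L^2(\pi)$ contained in $\cD$. This gives
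\[
1\ge\operatorname{tr}\Big(\iota'\,\frac{1-L}{1-2L}\,\iota'^*\Big)\ge\frac12\|\iota'\|_{\rm HS}^2=\frac12\sum_j\int b_j^2\,d\nu.
\]
If $\sum_jb_j(z)^2<\infty$, then evaluation at $z$ is $\cE_1$-bounded on $\cC$, hence on $\cD\cap C(K)$. So $\delta_z$ has finite energy, and $\{z\}$ has positive capacity.
\end{proof}

\section{Weak convergence of meeting times}\label{sec:conv}

From now on $(E_n,q_n,\pi_n)$ is a sequence of finite chains, and the objects of Section~\ref{sec:finite} carry an index $n$ where needed. We compare the chains with a Dirichlet space in the manner of Kuwae and Shioya \cite{KS}.

Let $\varphi_n:E_n\to K$ be maps such that $\pi_n\circ\varphi_n^{-1}\to\pi$ weakly, and let them act coordinatewise on $E_n^k$. Uniformly bounded functions $f_n$ on $E_n^k$ converge \emph{weakly} to $f\in L^\infty(\pi^k)$ if $\la f_n,g\circ\varphi_n\ra\to\la f,g\ra$ for all $g\in C(K^k)$. They converge \emph{strongly} if also $\|f_n\|\to\|f\|$; then $\|f_n-g\circ\varphi_n\|\to\|f-g\|$ for all continuous $g$. Every uniformly bounded sequence has a weakly convergent subsequence. Approximation by continuous functions shows that multiplication by a strongly convergent sequence preserves both kinds of convergence.

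The chains \emph{converge to the Dirichlet space} if $P_t(f\circ\varphi_n)\to P_tf$ weakly for all $f\in C(K)$ and $t>0$. By taking tensor products, the same then holds on $K^k$. Moreover,
\begin{equation}\label{eq:preserve}
P_t\text{ and }G_\beta\text{ preserve strong convergence and weak convergence.}
\end{equation}
Indeed, $\|P_tf\|^2=\la f,P_{2t}f\ra$ gives strong convergence of $P_t(f\circ\varphi_n)$. Contractivity extends this to all strongly convergent sequences, and symmetry then handles weakly convergent ones.

\begin{thm}\label{thm:conv}
Suppose that the chains converge to a Dirichlet space $(K,\pi,\cE)$ and that $v_n$ converges strongly to some $v$. Then $v$ is the potential of a stepping-stone space $(K,\pi,\cE,\nu)$. For all $k\ge2$ and $t_1,\dots,t_m\ge0$,
\[
\Big(\big(\varphi_n(Z^{(n)}_{t_l})\big)_l,\ (\tau^{(n)}_e)_e\Big)
\xrightarrow[n\to\infty]{\rm(d)}
\Big((Y_{t_l})_l,\ (\tau_e)_e\Big),
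\]
where the $\tau_e\in[0,\infty]$ are given by \eqref{eq:clock}.
\end{thm}

Under these hypotheses, which hold for the rest of the section, we say that the chains \emph{converge to the stepping-stone space}.

The difficulty is that $\nu_n$ may live on a set of negligible $\pi_n$-mass, about which convergence in $L^2$ says nothing. We first show that macroscopic functions cannot change quickly when the chains start from the meeting measure. Call a uniformly bounded sequence $g_n$ on $E_n^k$ \emph{steady} if, for every pair $e$,
\[
\lim_{\delta\downarrow0}\limsup_{n\to\infty}\E_{\nu_{n,e}}\Big[\sup_{t\le\delta}|g_n(Z_t)-g_n(Z_0)|\Big]=0.
\]
Sums and products of steady sequences are steady.

\begin{lem}\label{lem:steady}
If $F_n$ converges strongly and $\beta\ge1$, then $g_n=G_\beta F_n$ is steady.
\end{lem}

\begin{proof}
Since $Lg_n=\beta g_n-F_n$ is uniformly bounded, $g_n(Z_t)-g_n(Z_0)$ is a martingale up to an error $O(t)$. By Doob's $L^2$ inequality and boundedness, it suffices to prove that
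\[
\lim_{\delta\downarrow0}\limsup_{n\to\infty}D_{n,\delta}(g_n)=0,\qquad\text{where }
D_{n,\delta}(g)=\E_{\nu_{n,e}}|g(Z_\delta)-g(Z_0)|.
\]
Applying \eqref{eq:L1} to $|g|$ and $P_\delta|g|$ gives $D_{n,\delta}(G_\beta F)\le2\cE_1(G_\beta F)^{1/2}\le2\|F\|$. By approximation and linearity, we may therefore assume that $F_n=a_1\otimes\dots\otimes a_k$, where the $a_i:E_n\to[-1,1]$ depend on $n$. Then $g_n=\int_0^\infty e^{-\beta s}\bigotimes_iP_sa_i\,ds$ and $\cE(P_sa_i)\le1/s$.

For the two coordinates in $e$, use Proposition~\ref{prop:kato}(3). For the others, use $\E_\pi|b(X_\delta)-b(X_0)|^2\le2\delta\cE(b)$. We obtain, uniformly in $n$,
\[
D_{n,\delta}(g_n)\le C_k\int_0^\infty e^{-s}\big(\delta^{1/8}s^{-1/4}+\delta^{1/2}s^{-1/2}\big)\,ds\xrightarrow[\delta\downarrow0]{}0.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:measure}
Let $0\le\rho_n\le\nu_{n,e}$, and suppose that $w_n=G_1\rho_n$ converges weakly to $w$. Then $w=G_1\rho$ for a measure $\rho$ of finite energy. If $g_n$ is steady and converges strongly to $g\in\cD_k$, then $\int g_n\,d\rho_n\to\int g\,d\rho$.
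\end{lem}

\begin{proof}
The inequalities $0\le e^{-t}P_tw_n\le w_n\le1$ pass to the limit by \eqref{eq:preserve}. They imply
\[
t^{-1}\la w-e^{-t}P_tw,w\ra\le t^{-1}\la w-e^{-t}P_tw,1\ra\le1.
\]
So $w$ is a $1$-excessive element of $\cD_k$, and hence a potential. For fixed $\beta$, the resolvent equation gives
\[
\int\beta G_\beta g_n\,d\rho_n=\beta\la g_n-(\beta-1)G_\beta g_n,w_n\ra\xrightarrow[n\to\infty]{}\int\beta G_\beta g\,d\rho.
\]
Now let $\beta\to\infty$. Then $\beta G_\beta g\to g$ in $\cD_k$, while $\limsup_n\int|\beta G_\beta g_n-g_n|\,d\nu_{n,e}\to0$ by steadiness.
\end{proof}

\begin{lem}\label{lem:diagonal}
The function $v$ is the potential of a stepping-stone space.
\end{lem}

\begin{proof}
Lemma~\ref{lem:measure} with $k=2$ and $\rho_n=\nu_{n,\{1,2\}}$ gives $v=G_1\rho$, and clearly $v\le1$. For $a\in C(K)$, put $c_n=G_1(a\circ\varphi_n)$ and $c=G_1a$. The sequence $(c_n\otimes1-1\otimes c_n)^2$ vanishes on the diagonal, and it is steady by Lemma~\ref{lem:steady}. Hence $c\otimes1=1\otimes c$ holds $\rho$-a.e. Such functions $c$ are dense in $\cD$ and $\rho$ has finite energy, so the same holds for every $c\in\cD\cap C(K)$. Countably many of these separate points. Thus $\rho$ is carried by the diagonal.
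\end{proof}

The next lemma is the main step.

\begin{lem}\label{lem:killed}
Let $I$ be a set of pairs and let $t>0$. If $f_n\to f$ strongly, then $Q^I_tf_n\to Q^I_tf$ strongly. The same holds for weak convergence.
\end{lem}

\begin{proof}
Fix $\alpha\ge1$ and $f\in C(K^k)$ with $0\le f\le1$. Let $u_n=\int_0^\infty e^{-\alpha t}Q^I_t(f\circ\varphi_n)\,dt$, let $\rho_{n,e}$ be the measures of Proposition~\ref{prop:reaction}, and put $\rho_n=\sum_{e\in I}\rho_{n,e}$. We show that every weak limit point $u$ of $(u_n)$ solves \eqref{eq:system}.

\step{1} Along a further subsequence, each $G_1\rho_{n,e}$ converges weakly. Apply Lemma~\ref{lem:measure} to $\rho_{n,e}$ and to $\nu_{n,e}-\rho_{n,e}$. The two limit measures add up to $\nu_e$, so the first is $\theta_e\nu_e$ with $0\le\theta_e\le1$. The resolvent equation and \eqref{eq:preserve} now give the first equation in \eqref{eq:system}. In particular $u\in\cD_k$.

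For the second equation, fix $e\in I$ and $F\in C(K^k)$. Put $\psi_n=G_1(F\circ\varphi_n)$ and $\psi=G_1F$, so that $\psi_n$ is steady. Write $\approx$ between two quantities whose difference $\vep_{n,\beta}$ satisfies $\lim_{\beta\to\infty}\limsup_n|\vep_{n,\beta}|=0$. We have
\[
u_n=G_\beta\big(f\circ\varphi_n+(\beta-\alpha)u_n\big)-G_\beta\rho_n,
\]
and $u_n=0$ on $\Delta_e$. Integrating against $\psi_n\nu_{n,e}$ and using symmetry, we obtain
\begin{equation}\label{eq:balance}
\int G_\beta(\psi_n\nu_{n,e})\,d\rho_n\approx\int\psi_n\,\beta G_\beta u_n\,d\nu_{n,e}.
\end{equation}

\step{2} Consider the left side of \eqref{eq:balance}. By Proposition~\ref{prop:kato}(2), the measures $\rho_{n,e'}$ with $e'\ne e$ contribute $O(\beta^{-1/2})$. Next, with $\ell_n=d\nu_{n,e}/d\pi_n^k$,
\[
\int\big|G_\beta(\psi_n\nu_{n,e})-\psi_nG_\beta\nu_{n,e}\big|\,d\rho_{n,e}
\le\E_{\nu_{n,e}}\int_0^\infty e^{-\beta t}|\psi_n(Z_t)-\psi_n(Z_0)|\,\ell_n(Z_t)\,dt.
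\]
Fix $\eta>0$ and split the time integral at $R=\inf\{t:|\psi_n(Z_t)-\psi_n(Z_0)|>\eta\}$. Since $G_\beta\ell_n\le v_{n,e}\le1$, the strong Markov property bounds the right side by
\[
\eta+2\|F\|_\infty\,\E_{\nu_{n,e}}[e^{-\beta R}].
\]
The last expectation is $\approx0$ by steadiness, and $\eta$ is arbitrary. On $\Delta_e$ we have $G_\beta\nu_{n,e}=1-(\beta-1)G_\beta v_{n,e}$. The left side of \eqref{eq:balance} is therefore
\[
\approx\int\psi_n\big(1-(\beta-1)G_\beta v_{n,e}\big)\,d\rho_{n,e}
\xrightarrow[n\to\infty]{}\int\psi\big(1-(\beta-1)G_\beta v_e\big)\theta_e\,d\nu_e,
\]
by Lemmas~\ref{lem:steady} and~\ref{lem:measure}. As $\beta\to\infty$, this tends to $\int\psi h_e\theta_e\,d\nu_e$ by \eqref{eq:L1}.

\step{3} By steadiness of $\psi_n$, the right side of \eqref{eq:balance} is
\[
\approx\int\beta G_\beta(\psi_nu_n)\,d\nu_{n,e}=\beta\big\la\psi_nu_n,\ v_{n,e}-(\beta-1)G_\beta v_{n,e}\big\ra.
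\]
The first entry of the inner product converges weakly and the second strongly. So the limit in $n$ is $\int\beta G_\beta(\psi u)\,d\nu_e$. Since $\psi u\in\cD_k$, this tends to $\int\psi u\,d\nu_e$ as $\beta\to\infty$.

We have shown that $\int\psi(\theta_eh_e-u)\,d\nu_e=0$ for a dense set of $\psi\in\cD_k$. By \eqref{eq:L1} and regularity, $u=\theta_eh_e$ holds $\nu_e$-a.e.

\step{4} By Proposition~\ref{prop:unique}, $u_n\to\int_0^\infty e^{-\alpha t}Q^I_tf\,dt$ weakly for every $\alpha\ge1$. By linearity this holds for all $f\in C(K^k)$. The functions $t\mapsto\la f\circ\varphi_n,Q^I_t(f\circ\varphi_n)\ra$ are bounded and nonincreasing, and their Laplace transforms converge. Hence they converge at every $t>0$ to the continuous function $\la f,Q^I_tf\ra$. Polarization and the argument for \eqref{eq:preserve} complete the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:conv}]
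The first assertion is Lemma~\ref{lem:diagonal}. For the second, take numbers $s_e>0$, $e\in I$, and times $0=t_0<t_1<\dots<t_m$ that include them. Put $I_l=\{e\in I:s_e\ge t_l\}$. By the Markov property,
\begin{equation}\label{eq:product}
\E\Big[\prod_{l=0}^mf_l(Z_{t_l});\ \tau_e>s_e\text{ for }e\in I\Big]
=\big\la f_0,\ Q^{I_1}_{t_1}f_1\,Q^{I_2}_{t_2-t_1}f_2\cdots Q^{I_m}_{t_m-t_{m-1}}f_m\big\ra,
\end{equation}
where each operator acts on everything to its right. The same formula holds for $Y$ and the times \eqref{eq:clock}. By Lemma~\ref{lem:killed}, \eqref{eq:product} passes to the limit whenever the functions $f_l$ converge strongly, and one of them may converge only weakly. Continuous $f_l$ give the theorem.
\end{proof}

\section{Classification of the scaling limits}\label{sec:class}

\begin{thm}\label{thm:class}
{\rm (1)} Every sequence of finite chains has a subsequence that converges, along suitable maps $\varphi_n$, to a stepping-stone space.

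\noindent{\rm (2)} Every stepping-stone space is the limit of a sequence of finite chains.
\end{thm}

\begin{proof}[Proof of {\rm (1)}]
By \eqref{eq:vkernel}, $v_n$ is a positive semidefinite kernel. Write $v_n=\sum_jc_{n,j}\otimes c_{n,j}$ with orthogonal functions $c_{n,j}$ of nonincreasing norm, padded with zeros. Since $\sum_jc_{n,j}(x)^2=v_n(x,x)=1$, we have $|c_{n,j}|\le1$, $\sum_j\|c_{n,j}\|^2=1$ and $\sum_{j>J}\|c_{n,j}\|^4\le1/J$. Together with \eqref{eq:spectral} and $\cE(v_n)\le1$, this gives
\begin{equation}\label{eq:rank}
\Big\|v_n-\sum_{j\le J}P_sc_{n,j}\otimes P_sc_{n,j}\Big\|\le J^{-1/2}+s^{1/2}.
\end{equation}

Consider sequences $f=(f_n)$ of functions on $E_n$. Let $\mathcal A$ be the smallest unital $\mathbb Q$-algebra of such sequences that, for every rational $s>0$, contains each $(P_sc_{n,j})_n$ and is closed under $P_s$. It is countable, and $\sup_n(\|f_n\|_\infty+\cE(f_n))<\infty$ for each $f\in\mathcal A$.

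The maps $x\mapsto(f_n(x))_{f\in\mathcal A}$ send the sets $E_n$ into one countable product of compact intervals. Along a subsequence, the images of $\pi_n$ converge weakly to some $\pi$. Let $K$ be its support, and let $\varphi_n(x)$ be a point of $K$ nearest to the image of $x$. This last displacement tends to zero in $\pi_n$-probability. Hence $\pi_n\circ\varphi_n^{-1}\to\pi$, and each $f\in\mathcal A$ converges strongly to the corresponding coordinate function $\hat f$. Strong limits respect sums and products. So the functions $\hat f$ form an algebra $\hat{\mathcal A}$, which is dense in $C(K)$ by the Stone--Weierstrass theorem.

For rational $s$, define $P_s\hat f=\widehat{P_sf}$. Since $\|\widehat{P_sf}\|=\lim\|P_sf_n\|\le\|\hat f\|$, this is well defined and extends to a contraction of $L^2(\pi)$. By density, $P_sg_n\to P_sg$ strongly whenever $g_n\to g$ strongly. The limit operators are thus symmetric and Markov, and they form a semigroup. For $f\in\mathcal A$ we have $\|P_tf_n-P_sf_n\|^2\le|t-s|\cE(f_n)$. Therefore the semigroup extends to a strongly continuous one, and the convergence holds at all $t>0$.

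Let $(\cE,\cD)$ be its Dirichlet form. It contains $\hat{\mathcal A}$, because $s^{-1}\la\hat f-P_s\hat f,\hat f\ra\le\sup_n\cE(f_n)$. Each $P_s:L^2(\pi)\to\cD$ is continuous, and $P_sg\to g$ in $\cD$ for $g\in\cD$. Since $P_s\hat{\mathcal A}\subset\hat{\mathcal A}$ for rational $s$, it follows that $\hat{\mathcal A}$ is dense in $\cD$. So the form is regular. Finally, $v_n$ converges strongly by \eqref{eq:rank}, and Theorem~\ref{thm:conv} applies.
\end{proof}

\begin{proof}[Proof of {\rm (2)}]
Convergence to a stepping-stone space amounts to convergence of the countably many numbers
\begin{equation}\label{eq:numbers}
\la f,G_\alpha g\ra,\qquad\la v,f\otimes g\ra,\qquad\|v\|.
\end{equation}
Here $\alpha\ge1$ is rational, and $f,g$ range over a countable dense subset of $C(K)$ containing $1$, composed with $\varphi_n$ for a finite chain. By a diagonal argument, it suffices to approximate these numbers in successive steps.

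\step{1} \emph{Finite coalescence rates.} By Proposition~\ref{prop:points}, $\mathbf b(z)=(b_j(z))_j$ lies in $\ell^2$ for $\nu$-a.e.\ $z$. Choose a Borel set $B$ such that $\nu(K\setminus B)\le\vep$ and $\mathbf b(B)$ is totally bounded in $\ell^2$. Replace $\nu$ by $(1+\vep)^{-1}\1_B\nu$. This changes $v$ by a function of $\cE_1$-energy at most $2\vep$, and makes $h=1-v$ at least $\vep/(1+\vep)$.

Now $\kappa(dz)=\nu(dz)/h(z,z)$ is a finite measure on $B$ with bounded pair potential. For a measure $\rho$ with bounded potential, $\int F^2d\rho\le\|G_1\rho\|_\infty\cE_1(F)$ by \cite[Theorem~3.1]{SV}. So the form
\[
\cQ(F)=\cE_1(F)+\int F(z,z)^2\,\kappa(dz)
\]
is equivalent to $\cE_1$ on $\cD_2$, and $\cC\otimes\cC$ is a core for it. Since $\cQ(h,F)=\la1,F\ra$, the function $h$ minimizes $J(F)=\cQ(F)-2\la1,F\ra$.

\step{2} \emph{Finitely many meeting places.} Partition $B$ into finitely many Borel sets $B_i$ on which $\mathbf b$ has diameter at most $\eta$. Discard those with $\kappa(B_i)=0$ and pick $z_i\in B_i$. For $g\in\cC$ and $z\in B_i$,
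\begin{equation}\label{eq:osc}
|g(z)-g(z_i)|\le\eta\,\cE_1(g)^{1/2},\qquad|g(z)|\le C\,\cE_1(g)^{1/2}.
\end{equation}
In this step $C$ denotes constants independent of $\eta$, which is small. Put $\kappa^\eta=\sum_i\kappa(B_i)\delta_{z_i}$, and let $m$ be the probability proportional to $\pi+\eta\kappa+\eta\kappa^\eta$.

Since $m$ dominates a multiple of $\pi$, the Markovian form $(\cE,\cD\cap C(K))$ is closable in $L^2(m)$. Its closure is a Dirichlet form with core $\cC$. By \eqref{eq:osc}, $|\int g^2dm-\int g^2d\pi|\le C\eta\,\cE_1(g)$ on $\cC$. So the first family of numbers in \eqref{eq:numbers}, computed in $L^2(m)$, converges as $\eta\to0$.

Define $\cQ^\eta$ and $J^\eta$ like $\cQ$ and $J$, with $(m,\kappa^\eta)$ in place of $(\pi,\kappa)$. The $z_i$ are atoms of $m$, so the killing term is given by the bounded potential
\[
V=\sum_i\kappa(B_i)\,m(\{z_i\})^{-2}\,\1_{\{(z_i,z_i)\}}.
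\]
The minimizer of $J^\eta$ is $h^\eta=(1-L+V)^{-1}1$, where $L$ is now the pair generator on $L^2(m^2)$.

For $F\in\cC\otimes\cC$, pass from $F(z,z)$ to $F(z_i,z_i)$ through $F(z_i,z)$. By \eqref{eq:osc},
\begin{align*}
\sum_i\int_{B_i}|F(z,z)-F(z_i,z_i)|^2\,\kappa(dz)
&\le2\eta^2\Big(\int\cE_1(F(\cdot,z))\,\kappa(dz)+\int\cE_1(F(z,\cdot))\,\kappa^\eta(dz)\Big)\\
&\le C\eta\,\cQ^\eta(F).
\end{align*}
The last inequality holds because $\eta(\kappa+\kappa^\eta)\le Cm$. It follows that $\cQ\le(1+C\sqrt\eta)\cQ^\eta$ on $\cC\otimes\cC$, and that $J^\eta(F)\to J(F)$ for each fixed $F$ there. Also $|\int F\,dm^2-\int F\,d\pi^2|\le C\sqrt\eta\,(1+\cQ^\eta(F))$. Hence
\[
J^\eta(F)\ge(1-C\sqrt\eta)\,\cQ(F)-2\la1,F\ra-C\sqrt\eta,
\]
and so $\inf J^\eta\to\inf J$. If $F\in\cC\otimes\cC$ satisfies $J(F)\le\inf J+\delta$, then $\|F-h\|^2\le\delta$ and
\[
\limsup_{\eta\to0}\|F-h^\eta\|^2_{L^2(m^2)}\le\limsup_{\eta\to0}\big(J^\eta(F)-\inf J^\eta\big)\le\delta.
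\]
Since $F$ is continuous and $m\to\pi$ in total variation, the remaining numbers in \eqref{eq:numbers}, computed for $1-h^\eta$, converge to those of $v$.

\step{3} \emph{Finitely many colonies.} Fix $\eta$, and let $P_t$ be the semigroup on $L^2(m)$. Take refining finite partitions of $K$, with mesh tending to zero, in which each $\{z_i\}$ is a cell. Let $U_l$ be the conditional expectations. The operator $s^{-1}U_l(P_s-1)U_l$ generates a reversible chain on the cells of positive mass, and $V$ is constant on products of cells. As $l\to\infty$ and then $s\to0$, its semigroup converges strongly to $P_t$. Since $V$ is bounded, the Dyson series shows that the killed pair semigroups converge strongly as well. Mapping each cell to one of its points, we obtain convergence of \eqref{eq:numbers}.

\step{4} \emph{Voter models.} We now have finitely many cells $c$, rates $q(c,c')$ reversible for $m$, and killing rates $V(c,c)$. Replace each cell by $N$ sites of mass $m(c)/N$. A site of $c$ jumps to each site of $c'\ne c$ at rate $q(c,c')/N$, and to each other site of $c$ at rate $V(c,c)/2$. For irreducibility, add $m(c')/N^2$ to the rate of every jump into a site of $c'$. This is a finite reversible chain, and its cell moves with rates $q+O(1/N)$.

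Two copies at distinct sites meet at rate $V(c,c)+O(1/N)$ if both are in $c$, and at rate $O(1/N)$ if they are in different cells. The diagonal has mass $O(1/N)$. Hence the numbers \eqref{eq:numbers} converge as $N\to\infty$ to those of Step~3.
\end{proof}

\begin{eg}[Mean field]
Suppose that the spectral gaps $\mathbf g_n$ tend to infinity and that $\E[e^{-M}]\to\theta<1$. Then $\operatorname{Var}(v_n)\le\cE(v_n)/\mathbf g_n\to0$. So the chains converge to the one-point space, and the limit is Kingman's coalescent with pair rate $\theta/(1-\theta)$. If time is normalized by $\E[M]=1$, the inequality $|\P(M>t)-e^{-t}|\le1/\mathbf g_n$ of Aldous and Brown \cite{AB} gives $\theta=1/2$. Theorem~\ref{thm:forward} below then contains the reversible case of \cite[Theorem~4.1]{CC}, without the logarithmic factor in its spectral condition.
\end{eg}

\begin{eg}[Compact convergence]
Suppose that the chains converge to a Dirichlet space, and that uniformly bounded sequences of bounded energy on $E_n$ are strongly precompact. By \eqref{eq:rank}, $(v_n)$ is strongly precompact. Along any convergent subsequence,
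\[
\int G_1f\,d\nu=\la v,f\otimes1\ra=\lim_n\int G_1(f\circ\varphi_n)\,d\nu_n,\qquad f\in C(K),
\]
and these numbers determine $\nu$. So only the meeting measures need to converge. For transitive chains $\nu_n=\E[e^{-M}]\,\pi_n$, and a single number remains. If the limiting motion is Brownian motion on the circle, then $\kappa$ is a constant in $[0,\infty]$ times Lebesgue measure. Finite positive values give the circle version of the Wright--Fisher equation of \cite{MT}, and the value $\infty$ gives the model of \cite{DEFKZ}.
\end{eg}

\section{Weak and weak atomic convergence of empirical measures}\label{sec:forward}

Let the types lie in a compact metric space $(S,d)$. In the $n$th voter model $(\xi_t)$, let each site also mutate at rate $\mu_n(S)$ to a type with law $\mu_n/\mu_n(S)$. We record position and type through
\[
\zeta^n_t=\sum_{x\in E_n}\pi_n(x)\,\delta_{(\varphi_n(x),\,\xi_t(x))}\in\mathscr P(K\times S).
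\]
The marginal $\mathbf m^n_t$ on $S$ is the empirical measure studied in \cite{CC}. Let $\cZ$ be the set of probabilities on $K\times S$ of the form $\zeta=\pi(dx)\zeta(x,d\sigma)$.

Fix a stepping-stone space, a finite measure $\mu$ on $S$, a state $\zeta\in\cZ$ and $t>0$. Run the coalescent up to time $t$, and give the lineages conditionally independent types $\sigma'_j$ with laws $\zeta(Y^j_t,\cdot)$. Pass the types of the living lineages down the genealogy to time $0$, with mutations along its edges according to $\mu$. Let $\sigma_i$ be the type that reaches leaf $i$. The \emph{stepping-stone process} has the transition function $\mathsf T_t$ determined by
\begin{equation}\label{eq:moments}
\int\mathsf T_t(\zeta,d\zeta')\prod_{i=1}^k\zeta'(f_i)=\E\prod_{i=1}^kf_i(Y^i_0,\sigma_i),\qquad f_i\in C(K\times S).
\end{equation}
Its existence is part of the next theorem. When $K$ is a point and $0<\kappa<\infty$, it is the Fleming--Viot process.

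Convergence in the weak atomic topology of $\mathscr P(S)$ means weak convergence together with convergence of the sum of the squared atoms. The ranked atom sizes are continuous in this topology \cite[Lemmas~2.2 and~2.5]{EK}.

\begin{thm}\label{thm:forward}
Suppose that the chains converge to $(K,\pi,\cE,\nu)$, that $\mu_n\to\mu$ weakly, and that $\zeta^n_0$ converges in distribution to $\zeta_0$.

\noindent{\rm (1)} Formula \eqref{eq:moments} defines a Markov transition function on $\cZ$. The finite-dimensional distributions of $\zeta^n$ converge to those of the stepping-stone process started from $\zeta_0$.

\noindent{\rm (2)} If $v<1$ holds $\pi^2$-a.e., then the convergence holds in $D(\R_+,\mathscr P(K\times S))$ and the limit is continuous.

\noindent{\rm (3)} Suppose, in addition to the hypothesis of {\rm (2)}, that $\mathbf m^n_0$ converges in distribution in the weak atomic topology, and that
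\[
\lim_{\vep\downarrow0}\limsup_{n\to\infty}\omega_n(\vep)=0,\qquad\text{where }\omega_n(\vep)=\sup_{\sigma\in S}\mu_n\{0<d(\cdot,\sigma)\le\vep\}.
\]
Then $\mathbf m^n$ converges in $D(\R_+,\mathscr P(S))$ for the weak atomic topology.
\end{thm}

By Theorem~\ref{thm:class} and compactness, part (1) applies along a subsequence to any reversible voter models with bounded mutation rates and arbitrary initial states. The proof uses the following fact, which is proved in Section~\ref{sec:dual}.

\begin{prop}\label{prop:cont}
Let $\tau=(\tau_e)$ be the limit array in Theorem~\ref{thm:conv}, and fix $t>0$. Almost surely, the ancestors at time $t$ and the pairwise merger times, viewed as functions of the array through \eqref{eq:rule}, are continuous at $\tau$. Moreover, $\P(\tau_{12}=0)=\pi^2\{v=1\}$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:forward}]
(1) First suppose that the initial types are independent with laws $\lambda_n(x,\cdot)$, and that the mean of $\zeta^n_0$ converges to $\zeta\in\cZ$. This includes deterministic initial states. It means that $\lambda_n(\cdot,b)\to\zeta(\cdot,b)$ weakly for each $b\in C(S)$. Every $\zeta\in\cZ$ arises in this way: couple $x\sim\pi_n$ with $z\sim\pi$ so that the distance from $\varphi_n(x)$ to $z$ tends to zero in probability, and put $\lambda_n(x,\cdot)=\E[\zeta(z,\cdot)\mid x]$.

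By duality (Section~\ref{sec:construct}), the moments of $\zeta^n_t$ are given by the right side of \eqref{eq:moments}, built from the finite chains, with $\sigma'_j$ drawn from $\lambda_n(X^j_t,\cdot)$. Apply \eqref{eq:product} with the weakly convergent function $\bigotimes_j\lambda_n(\cdot,g_j)$ at time $t$, where $g_j\in C(S)$. It shows that the starting points, the meeting times and the types $\sigma'_j$ converge jointly in distribution. Given the ancestors, the law of the leaf types depends continuously on the merger times, the $\sigma'_j$ and the mutation measure. By Proposition~\ref{prop:cont} the moments converge. Since $\mathscr P(K\times S)$ is compact, the law of $\zeta^n_t$ converges to a law $\mathsf T_t(\zeta,\cdot)$ on $\cZ$ satisfying \eqref{eq:moments}.

This holds for every convergent sequence of deterministic initial states. The Markov property, Skorokhod's representation and induction on the number of times therefore give convergence of the finite-dimensional distributions. Applied to the independent initial types above, the same argument gives $\mathsf T_{s+t}=\mathsf T_s\mathsf T_t$.

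(2) Let $f=a\otimes b$ with $a\in C(K)$ and $b\in C(S)$. By duality and stationarity, for every initial state $\xi$, the first two moments of $\zeta^n_\delta(f)$ differ from $\zeta^n_0(f)$ and $\zeta^n_0(f)^2$ by at most $C_f\,\epsilon_n(\delta)$, where
\[
\epsilon_n(\delta)=\P(M\le\delta)+\delta\mu_n(S)+\big(\E|a(\varphi_n(X_\delta))-a(\varphi_n(X_0))|^2\big)^{1/2}.
\]
Hence $\sup_\xi\E_\xi|\zeta^n_\delta(f)-\zeta^n_0(f)|^2\le C'_f\,\epsilon_n(\delta)$. The function $\epsilon_n$ is nondecreasing by reversibility. Since $\P(\tau_{12}=0)=0$, Theorem~\ref{thm:conv} gives $\lim_{\delta\downarrow0}\limsup_n\epsilon_n(\delta)=0$. By Aldous's criterion, $\zeta^n(f)$ is tight. Its jumps are at most $2\|f\|_\infty\max\pi_n$, and $(\max\pi_n)^2\le\P(M=0)\to0$. So it is $C$-tight, which suffices because the state space is compact.

(3) We follow the argument of \cite[Section~5]{CC}. Put $f_\vep=(1-d/\vep)^+\1_{\{d>0\}}$ and
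\[
F_\vep(\xi)=\sum_{x,y}\pi_n(x)\pi_n(y)f_\vep(\xi(x),\xi(y)).
\]
Given weak convergence, the criterion \cite[(2.21)]{EK} reduces the claim to showing that $\sup_{t\le T}F_\vep(\xi_t)\to0$ in probability as $n\to\infty$ and then $\vep\to0$, for each $T$.

By stationarity of $\pi_n$, voting contributes $-2\sum_{x,y}\pi_n(x)^2q_n(x,y)f_\vep(\xi(x),\xi(y))\le0$ to the drift of $F_\vep$. Mutation contributes at most $2\omega_n(\vep)$. So $F_\vep(\xi_t)+2\omega_n(\vep)(T-t)$ is a nonnegative supermartingale on $[0,T]$, and
\[
\P\Big(\sup_{t\le T}F_\vep(\xi_t)\ge\delta\Big)\le\delta^{-1}\big(\E F_\vep(\xi_0)+2T\omega_n(\vep)\big).
\]
As a function of the empirical measure, $F_\vep$ is bounded, is continuous in the weak atomic topology, and tends to zero pointwise as $\vep\to0$. The right side therefore vanishes in the double limit.
\end{proof}

We turn to the setting of \cite{Aldous}: there is no mutation, and all initial opinions are distinct. Let $\mathfrak a^n_1(t)\ge\mathfrak a^n_2(t)\ge\cdots$ be the $\pi_n$-masses of the opinions at time $t$. The \emph{diversity} is $\sum_i\mathfrak a^n_i(t)^2$, the \emph{entropy} is $-\sum_i\mathfrak a^n_i(t)\log\mathfrak a^n_i(t)$, and the \emph{consensus time} $\mathsf C_n$ is the first time at which one opinion remains. Write $\thit$ for the largest expected hitting time of one site from another.

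\begin{thm}\label{thm:clusters}
Suppose that the chains converge to a stepping-stone space with coalescent $(\Pi_t)$. Fix $t>0$, and let $\mathfrak a_1(t)\ge\mathfrak a_2(t)\ge\cdots$ be the block frequencies of $\Pi_t$.

\noindent{\rm (1)} The sequence $(\mathfrak a^n_i(t))_i$ converges in distribution to $(\mathfrak a_i(t))_i$ in the product topology, and the diversity converges with it.

\noindent{\rm (2)} If $\sup_n\thit^{(n)}<\infty$, then the entropy at time $t$ converges as well, and $\mathsf C_n$ converges in distribution to $\mathsf C=\inf\{s:\Pi_s\text{ has one block}\}$.

\noindent{\rm (3)} If $v<1$ holds $\pi^2$-a.e., then the masses and the diversity converge as processes, with continuous limits. If also $\sup_n\thit^{(n)}<\infty$, then the entropy converges in $D([t,\infty),\R)$.
\end{thm}

Some condition is needed in (2). On the star with $n$ leaves and unit total jump rates, the entropy and the consensus time both diverge. For transitive chains the condition holds on the meeting time scale, since $\thit\le4\E[M]$; see \cite[Section~1.2]{HLYZ}. It enters through the following bounds, proved in Section~\ref{sec:dual}.

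\begin{prop}\label{prop:number}
For a finite chain, the number $N_t$ of opinions at time $t$ satisfies $\E N_t\le2+12\thit/t$. Also $p_t(x,y)\le1+\thit/t$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:clusters}]
(1) Sample sites independently from $\pi_n$ and group them by opinion at time $t$. This gives an exchangeable partition with frequencies $(\mathfrak a^n_i(t))$. By duality, Theorem~\ref{thm:conv} and Proposition~\ref{prop:cont}, it converges in distribution to $\Pi_t$. Convergence of exchangeable partitions is equivalent to convergence of their ranked frequencies \cite[Theorem~2.3]{Pitman}. The diversity is a continuous function of these because $\mathfrak a_i\le1/i$.

(2) By Proposition~\ref{prop:number}, $\P(\mathfrak a^n_{r+1}(t)>0)\le C_t/r$. The same bound holds in the limit. Truncating the entropy to $r$ terms therefore proves its convergence.

For the consensus time, (1) gives
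\[
\limsup_n\P(\mathsf C_n\le t)\le\P(\mathfrak a_1(t)=1)\le\P(\mathsf C\le t).
\]
Conversely, let $B$ be the set of sites not holding the heaviest opinion at time $t$. Start dual chains from all sites at time $t+2\delta$ and run them back to time $t$. If none ends in $B$, there is consensus at time $t+2\delta$. Given the configuration at time $t$, the expected number ending in $B$ is at most $\E N_\delta\,\|p_\delta\|_\infty\,\pi_n(B)\le C_\delta\pi_n(B)$. Hence
\[
\P(\mathsf C_n\le t+2\delta)\ge\P(\mathfrak a^n_1(t)>1-\vep)-C_\delta\,\vep.
\]
Letting $n\to\infty$ and then $\vep\to0$, we get $\liminf_n\P(\mathsf C_n\le t+2\delta)\ge\P(\mathfrak a_1(t)=1)\ge\P(\mathsf C<t)$. Since $t$ and $\delta$ are arbitrary, $\mathsf C_n\to\mathsf C$ in distribution.

(3) Label the initial opinions by independent uniform points of $S=[0,1]$. Since $\max\pi_n\to0$, Theorem~\ref{thm:forward}(3) applies with $\zeta_0=\pi\otimes{\rm Leb}$. The ranked masses and the diversity thus converge as processes. The limits are continuous because the jumps vanish. As $N_s$ is nonincreasing, the truncation in (2) works simultaneously for all $s\ge t$.
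\end{proof}

\section{Duality}\label{sec:dual}

\subsection{Coalescing chains from independent chains}\label{sec:construct}

In the graphical representation of the voter model, the types at given sites at time $t$ are found by running coalescing $q$-chains backward from those sites, reading the initial types at their endpoints, and applying the mutations along their paths; see \cite[Section~6]{CC}.

Apply the rule \eqref{eq:rule} to the first meeting times of independent chains. It removes chain $j$ at the first time that $j$ shares a site with a living chain of lower index. So the living chains occupy distinct sites and move independently, and two of them merge when they meet. This is the system of coalescing chains, which gives the duality used in Section~\ref{sec:forward}.

The genealogy is not a continuous function of the meeting times at every array. The following bound, which is uniform over all finite chains, excludes the harmful ties.

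\begin{prop}\label{prop:triple}
For three independent stationary copies of a finite chain, let $\tau_{(1)}\le\tau_{(2)}$ be the two smallest of $\tau_{12},\tau_{13},\tau_{23}$. For all $s,\delta>0$,
\[
\P\big(\tau_{(1)}\ge s,\ \tau_{(2)}\le\tau_{(1)}+\delta\big)\le6\sqrt{2\delta/s}.
\]
\end{prop}

\begin{proof}
Let $R=\tau_{12}$, and let $\mathscr F$ be generated by $X^1,X^2$ up to time $R$. For $i=1,2$, let $B_i$ be the event that $X^3$ meets neither $X^1$ nor $X^2$ before $R$, and meets $X^i$ during $[R,R+\delta]$. Put $\gamma_i=\P(B_i\mid X^1,X^2)$.

Given $\mathscr F$, the futures of $X^1$ and $X^2$ are independent and identically distributed, and hence so are $\gamma_1$ and $\gamma_2$. Introducing a fourth independent chain, we get
\[
\P(B_i,\,R\ge s)^2\le\E[\gamma_1\gamma_2;\,R\ge s]\le\P\big(\tau_{13},\tau_{24}\ge s,\ |\tau_{13}-\tau_{24}|\le\delta\big).
\]
Here $\tau_{13}$ and $\tau_{24}$ are independent copies of $M$. By reversibility, $\P(M>t)$ is completely monotone, so the density of $M$ at $t>0$ is at most $1/t$. The right side is thus at most $2\delta/s$. Sum over $i$ and over the three choices of the first pair.
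\end{proof}

\subsection{Proofs of Propositions~\ref{prop:cont} and~\ref{prop:number}}

\begin{proof}[Proof of Proposition~\ref{prop:cont}]
We have $H^e_{0+}\in\{0,\infty\}$, and almost surely $\tau_e=0$ exactly when $H^e_{0+}=\infty$. By Blumenthal's zero--one law and Proposition~\ref{prop:unique},
\begin{equation}\label{eq:zero}
\{\tau_{ij}=0\}=\{v(Y^i_0,Y^j_0)=1\}\quad\text{a.s.}
\end{equation}
This proves the last assertion. We claim that, almost surely, for distinct $i,j,l$:
\begin{itemize}
\item[(a)] disjoint pairs do not have equal times in $(0,\infty)$;
\item[(b)] if the minimum of $\tau_{ij},\tau_{il},\tau_{jl}$ lies in $(0,\infty)$, it is attained only once;
\item[(c)] if $\tau_{ij}=\tau_{il}=0$, then $\tau_{jl}=0$.
\end{itemize}
Property (a) follows from independence and the absence of atoms in $(0,\infty)$. Property (b) follows from Proposition~\ref{prop:triple}, Theorem~\ref{thm:conv} and the portmanteau theorem.

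For (c), consider finite chains, and let each of $X^2,X^3$ follow $X^1$ from the time it first meets $X^1$. Until they meet each other, the two modified chains are driven by different chains, so they move as an independent pair. Therefore
\[
\P_{x,y,z}(\tau_{12}\vee\tau_{13}\le\delta)\le\P_{y,z}(M\le\delta).
\]
Integrate against a nonnegative continuous function of $(\varphi_n(y),\varphi_n(z))$, and let $n\to\infty$ and then $\delta\to0$. By \eqref{eq:zero},
\[
\P(\tau_{12}=\tau_{13}=0\mid Y^2_0,Y^3_0)\le\1_{\{v(Y^2_0,Y^3_0)=1\}},
\]
which gives (c).

Now fix an array satisfying (a)--(c), none of whose entries equals $t$, and perturb it slightly. By (c), the pairs with time zero form disjoint cliques. Whatever the order of their perturbed times, the least member of each clique survives them and becomes the ancestor of the whole clique.

Proceed through the finite positive values $s$ of the array in increasing order. Two lineages alive just before $s$ have time at least $s$. By (a) and (b), at most one pair of living lineages has time exactly $s$. In the perturbed array, this pair produces the only merger near $s$. So the same mergers occur, at nearby times.
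\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:number}]
We use the meeting time bound and the method of restricted killings of Oliveira \cite{O12}. The semigroup killed at one site has $L^2$ norm at most $e^{-s/\thit}$ at time $s$, because the reciprocal of its lowest eigenvalue is a mean hitting time. Multiplying these bounds shows that a stationary chain avoids a given step path during $[0,s]$ with probability at most $e^{-s/\thit}$.

By duality, $N_t$ has the law of the number of particles at time $t$ in the coalescing system started from all sites. At time $t$, start an independent chain from each particle, and add $r$ independent stationary chains. Each particle follows its own chain until it meets an added chain, and follows that one afterwards. Two particles that meet continue along one of their chains, an added one if possible. Particles at distinct sites follow distinct chains, so this is again the coalescing system. At time $t+s$, each particle follows either an added chain or an original chain that has avoided all the added ones. Thus
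\[
\E N_{t+s}\le r+e^{-rs/\thit}\,\E N_t.
\]
Let $t_j$ be the first time at which $\E N_t\le2^j$. For $j\ge1$, the choice $r=2^{j-1}$ gives $t_j-t_{j+1}\le2^{1-j}\thit\log4$. Since $t_j=0$ for large $j$, we get $t_j\le6\cdot2^{-j}\thit$. This proves the first bound.

For the second, $p_t(x,x)-1$ is nonnegative and nonincreasing in $t$. Its integral over $(0,\infty)$ is the mean hitting time of $x$ from $\pi$ \cite[Chapter~2]{AF}. So $p_t(x,x)\le1+\thit/t$, and $p_t(x,y)^2\le p_t(x,x)p_t(y,y)$ completes the proof.
\end{proof}

\end{document}
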